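# Tracy–Widom formulas for every rational β

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ramírez, Rider and Virág defined the Tracy–Widom law for all $\beta>0$ and asked for the analogue of the Painlevé formulas known at $\beta=1,2,4$. We give such a formula for every rational $\beta=2p/q$, and for every eigenvalue. It is built from a $q\times q$ matrix Painlevé II transcendent with explicit Stokes data and a linear differential system of rank $p$. For even $\beta$ the transcendent is the Hastings–McLeod function. We also prove a converse: the Bloemendal–Virág function has a Lax representation of finite rank only if $\beta$ is rational. As an application we prove the Borot–Nadal right tail conjecture for rational $\beta$.

## 1. Introduction and results

Let $\xi_1>\xi_2>\cdots$ be the negatives of the eigenvalues of the stochastic Airy operator $-\frac{d^2}{dx^2}+x+\frac2{\sqrt\beta}b'_x$ on the half-line, with Dirichlet boundary condition. By [RRV] this is the soft edge limit of the $\beta$-ensembles. Put
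$$N(x)=\#\{k:\xi_k>x\},\qquad \mathrm{TW}_\beta(x)=\mathbb P(N(x)=0).$$
The boundary condition $\psi'(0)=w\psi(0)$ gives instead the law $\mathrm{TW}_{\beta,w}$ of the top eigenvalue in a rank one spiked model. Throughout we use the variables
$$\kappa=\beta/2,\qquad t=\kappa^{2/3}x,\qquad z=\kappa^{1/3}w,\qquad \varphi=z^3/3-tz .$$
Bloemendal and Virág [BV] showed that $\mathrm{TW}_{\beta,w}(x)$ is annihilated by
$$\mathcal P=\kappa\,\partial_t+\partial_z^2+(t-z^2)\partial_z .$$

**Previous results.** Tracy and Widom [TW] expressed $\mathrm{TW}_1,\mathrm{TW}_2,\mathrm{TW}_4$ through the Hastings–McLeod solution of Painlevé II. Finding the equivalent for general $\beta$ is posed as an important problem in [RRV, §3]. The formulas for $\beta=2,4$ were rederived from $\mathcal P$ in [BV], which asks for which other $\beta$ such a structure exists.

Rumanov [R1, R2] found Lax pairs for $\mathcal P$ at even $\beta$ and derived, partly heuristically, a formula for $\beta=6$. That case was developed in [GIKM, IP], and the preprint [L] identifies the relevant solution of the auxiliary equations. A rigorous formula for all even $\beta$ is listed as open by Deift [D] and by Its and Prokhorov [IP]. I know of no proposed formula for $\mathrm{TW}_\beta$ when $\beta$ is neither $1$ nor even. The right tail for general $\beta$ was determined up to a factor $x^{o(1)}$ in [DV], and its exact form was conjectured in [BN].

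### The Painlevé transcendent

Let $\kappa=p/q$ with positive integers $p,q$, **not necessarily coprime**. Vector and matrix indices start at $0$. Put $a=e^{i\pi\kappa}$ and define the $q\times q$ matrices
$$\Pi=\operatorname{diag}(0,\dots,0,1),\qquad \Theta=\operatorname{diag}(\theta_n)=\kappa I-p\Pi .$$

**Riemann–Hilbert problem.** Given $t\in\mathbb C$, find an entire $2q\times2q$ matrix function $X(z)$, with columns $G_0,\dots,G_{q-1},F_1,\dots,F_q$, that has the following property. Set $F_0=G_0$, $G_q=0$, and
$$J_n^\pm=a^{\mp1}G_{n+1}-a^{\pm n}F_{n+1},\qquad H_n^\pm=a^{\mp n}(G_n-J_n^\pm),\qquad 0\le n<q.\tag{1}$$
Let $F,G,H^\pm,J^\pm$ be the blocks formed by the columns with indices $0,\dots,q-1$. Define $Y_1,\dots,Y_6$ to be
$$(F,J^+),\quad(H^+,J^+),\quad(H^+,G),\quad(H^-,G),\quad(H^-,J^-),\quad(F,J^-).$$
We require, as $z\to\infty$ with $(k-1)\pi/3\le\arg z\le k\pi/3$,
$$Y_k=\Big(I+\frac{m_1}{z}+O(z^{-2})\Big)Y_\infty,\qquad Y_\infty=\begin{pmatrix}I&0\\0&e^{\varphi}(-z)^{\Theta}\end{pmatrix},\tag{2}$$
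where $\arg(-z)=\arg z-\pi$.

In terms of $q\times q$ blocks, define $u=-m_1^{12}$ and $v=m_1^{21}$. A prime denotes $d/dt$. Put
$$h=u'v'-tuv-uvuv,\qquad \tilde h=v'u'-tvu-vuvu,$$
$$A=\begin{pmatrix}uv&-zu-u'\\-zv+v'&z^2-t-vu\end{pmatrix},\qquad C=\begin{pmatrix}-h&u(p\Pi-I)\\(p\Pi-I)v&z(2I-p\Pi)-\tilde h\end{pmatrix}.$$

### The formula

Consider row vectors $r=(f,g)$, where $f=\sum f_kz^k$ and $g=\sum g_kz^k$ are polynomials in $z$ whose coefficients are $\mathbb C^q$-valued meromorphic functions of $t$. Impose
$$\mathcal Lr:=\kappa r_t+r_{zz}+r_z(2A+t-z^2)+rC=0.\tag{3}$$
Comparing powers of $z$ turns (3) into linear ordinary differential equations, with linear constraints, for the $f_k,g_k$. Define
$$(E_0,\dots,E_{q-1})=f_0+\sum_{k\ge1}g_kM_k,\qquad M_1=v,\quad M_{k+1}=-M_k'-\sum_{\substack{i+j=k\\ i,j\ge1}}M_iuM_j.\tag{4}$$

**Theorem 1.** *Let $\beta=2p/q$.*

*(i) The Riemann–Hilbert problem has a unique solution, meromorphic in $t\in\mathbb C$ and without poles for large real $t$. The matrices $u,v$ satisfy*
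$$u''=tu+2uvu,\qquad v''=tv+2vuv,\qquad u'v=uv',\qquad vu'-v'u=\Theta.\tag{5}$$
*If $q=1$, then $u=v$ is the Hastings–McLeod function.*

*(ii) The polynomial solutions of (3) form a complex vector space of dimension $p$. They have degree at most $\max(p-2,0)$. If $p\ge2$, each nonzero solution has an index $m\in\{0,\dots,p-1\}$ such that the largest coefficient of the last entry of $g$ has modulus*
$$\exp\Big(-\tfrac23\big(2q-1-2m/\kappa+o(1)\big)t^{3/2}\Big),\qquad t\to+\infty .$$
*Up to a scalar there is exactly one solution of index $0$. Call it recessive. If $p=1$, call every nonzero solution recessive.*

*(iii) The recessive solution can be normalized so that $E_0(t)\to1$ as $t\to+\infty$. Then the $E_n$ and $rF_0$ are entire functions, and for all real $x,w$ and $0\le n<q$,*
$$\boxed{\ \mathrm{TW}_\beta(x)=E_0(t),\qquad \mathbb P(N(x)=n)=E_n(t),\qquad \mathrm{TW}_{\beta,w}(x)=(rF_0)(t,z).\ }$$

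Since $p/q$ need not be reduced, this gives the law of every $\xi_k$.

The matrix $u$ is invertible for large $t$, by Lemma 4 below. By (5), $Q=u^{-1}u'$ satisfies $Q''=2Q^3-2tQ+I$ and $[Q',Q]=2\Theta$. This is the matrix form of the $q$-particle Calogero–Painlevé II system [BCR].

**Corollary 2.** *Let $\beta$ be rational and $n\ge1$. The distribution function of $\xi_n$ is entire and satisfies an algebraic differential equation. As $x\to\infty$,*
$$\mathbb P(\xi_n>x)=\Bigg(\prod_{j=1}^n\frac{\Gamma(j\kappa)\,\Gamma(1+(j-1)\kappa)}{2\pi}\Bigg)\frac{e^{-\frac23n\beta x^{3/2}}}{(4\beta x^{3/2})^{\beta n^2/2}}\,\big(1+O(x^{-3/2})\big).$$

The case $n=1$ is the Borot–Nadal conjecture in the form stated in [IP].

**Theorem 3.** *Let $\beta>0$. The function $\mathrm{TW}_{\beta,w}(x)$ satisfies, on some open rectangle, a nonzero linear differential equation in $w$ with coefficients polynomial in $w$ and analytic in $x$ if and only if $\beta$ is rational.*

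Any representation through a Lax pair of finite rank, with coefficients rational in $w$, yields such an equation. So Theorem 1 covers exactly those $\beta$ for which a formula of this kind exists. Theorem 3 does not exclude formulas of other kinds at irrational $\beta$.

### Examples

**Even $\beta=2p$.** Take $q=1$. Then $u$ is the Hastings–McLeod function, $h=\int_t^\infty u^2$, and (3) reads
$$\begin{aligned}
&pf_t+f_{zz}+(t-z^2+2u^2)f_z-2(zu-u')g_z-hf+(p-1)ug=0,\\
&pg_t+g_{zz}+(z^2-t-2u^2)g_z-2(zu+u')f_z+\big((2-p)z-h\big)g+(p-1)uf=0.
\end{aligned}$$
For $p=1$ we get $E_0=\exp(-\int_t^\infty h)$. For $p=2$ we get $E_0=\exp(-\frac12\int_t^\infty h)\cosh(\frac12\int_t^\infty u)$. These are the formulas of Tracy and Widom. For $p=3$ we get $E_0=f+ug_1$, where
$$3f'=hf-2ug_0-2u'g_1,\qquad 3g_0'=hg_0+(t+2u^2)g_1-2uf,\qquad 3g_1'=hg_1+g_0,$$
with $f\to1$ and $g_0,g_1=O(e^{-t^{3/2}/3})$. After rescaling the unknowns, this is the linear system in [L].

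**$\beta=2/q$.** Here $r=(E,0)$, and (3) says that $E'=qEh$ and $Eu(I-\Pi)=0$. So $E$ is proportional to the last row $\eta$ of $u^{-1}$, and
$$\mathrm{TW}_{2/q}(x)=\exp\Big(-q\int_{q^{-2/3}x}^\infty\frac{(\eta h)_0}{\eta_0}\,dt\Big).$$

### Method

The relations (1) are chosen so that $rF_n$ has the same limit at $z=-\infty$ as $rF_{n-1}$ has at $z=+\infty$. This is the restart rule of the Riccati diffusion of [RRV]. The resulting chain of Stokes relations closes after $q$ steps because $a^{2q}=1$.

Seeking a solution of $\mathcal P$ as a polynomial combination of Painlevé wave functions goes back to [BV, R1, GIKM]. That monodromy simplifies at special central charges is familiar in conformal field theory [ILT, BGS]. We use no results from that theory.

## 2. Standard results used

**(A) The diffusion** ([RRV, Theorem 1.2 and §3], [BV, Theorem 1.7]). Let
$$dZ=\kappa^{-1}(t-Z^2)\,dt+\sqrt{2/\kappa}\,db,$$
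restarted at $+\infty$ after each explosion to $-\infty$. Almost surely there are finitely many explosions and $Z_T/\sqrt T\to1$. From the starting point $(t,+\infty)$, the number of explosions has the law of $N(x)$. From $(t,z)$, the probability of no explosion is $\mathrm{TW}_{\beta,w}(x)$.

In (B) and (C) the contour consists of finitely many analytic arcs. The jump matrices are analytic near each arc and have trivial cyclic product at each intersection.

**(B) Small norm theorem** ([DZ], [DKMVZ, §7]). Suppose the contour consists of two circles and of arcs outside them, and let $\lambda\to\infty$. Suppose the jumps near the arcs are $I+O(e^{-c\lambda^2(1+|\zeta|)})$. Suppose that near the circles the jump condition is
$$R_{\rm out}=R_{\rm in}\big(I+\lambda^{-1}W_1+\lambda^{-2}W_2+O(\lambda^{-3})\big),$$
where $W_1,W_2$ are independent of $\lambda$ and meromorphic in the discs.

Then for large $\lambda$ there is a solution with $R(\infty)=I$, and uniformly
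$$R=I+\lambda^{-1}R_1+\lambda^{-2}R_2+O(\lambda^{-3}).$$
Outside the discs, $R_1$ is the sum of the principal parts of $W_1$, and $R_2$ is the sum of those of $(R_{1,\rm out}-W_1)W_1+W_2$. The expansion in $\lambda$ also holds for each coefficient and each remainder of the asymptotic series of $R$ at $\zeta=\infty$.

**(C) Analytic Fredholm alternative** ([Z], [BIK]). Suppose the jumps are entire in $t$ and tend to $I$ exponentially at infinity, locally uniformly in $t$. If the normalized problem has an invertible solution for one $t$, then it has a solution meromorphic in $t$. The positions of the poles, and bounds on their orders, are independent of $z$. Away from the poles the solution has a full asymptotic series in $1/z$, locally uniform in $t$ and differentiable in $z$ and $t$.

**(D) Perron's theorem** ([H, Ch. X, §11]). Consider a system $dc/ds=(\operatorname{diag}(\mu_0,\dots,\mu_{p-1})+o(1))c$ with continuous coefficients and $\mu_0<\dots<\mu_{p-1}$. Each nonzero solution has an index $m$ such that $c_j=o(|c_m|)$ for $j\ne m$ and $\log|c|=\mu_ms+o(s)$. Up to a scalar, exactly one solution has index $0$.

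**(E) Parabolic cylinder functions** ([DLMF, §§12.2, 12.5, 12.9]). Let $w_0=1$, and for $\nu>0$ let
$$w_\nu(x)=e^{x^2/4}D_{-\nu}(x)=\frac1{\Gamma(\nu)}\int_0^\infty\xi^{\nu-1}e^{-\xi^2/2-x\xi}\,d\xi .$$
This function solves $w''-xw'-\nu w=0$. As $x\to\infty$,
$$w_\nu(x)=x^{-\nu}(1+\cdots),\qquad|\arg x|\le\tfrac{2\pi}3,\tag{6}$$
$$w_\nu(-x)-e^{\pm i\pi\nu}w_\nu(x)=\frac{\sqrt{2\pi}}{\Gamma(\nu)}\,x^{\nu-1}e^{x^2/2}(1+\cdots),\qquad-\tfrac\pi6\le\pm\arg x\le\tfrac{7\pi}6.\tag{7}$$
Here $1+\cdots$ denotes an asymptotic series in $x^{-2}$.

## 3. The Riemann–Hilbert problem for large $t$

Write $[n]=a^n-a^{-n}$ and $J_{-1}^\pm=0$. From (1), for $0\le n<q$,
$$\begin{aligned}
H_n^\pm&=F_n-a^{\mp n}J_n^\pm+a^{\mp(n-1)}J_{n-1}^\pm,&&\text{(8a)}\\
G_n&=J_n^\pm+a^{\pm n}H_n^\pm,&&\text{(8b)}\\
H_n^+-H_n^-&=[n+1]G_{n+1}-[n]G_n,&&\text{(8c)}\\
aJ_n^+-a^{-1}J_n^-&=-[n+1]F_{n+1}.&&\text{(8d)}
\end{aligned}$$
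Since $[q]=0$, the column $F_q$ does not occur in (8d). Hence (8a)–(8d) relate cyclically consecutive $Y_k$ by constant invertible block triangular matrices. These are the Stokes data. Since $Y_1$ determines $X$, we have $Y_k=XC_k$ with constant invertible $C_k$.

As $\operatorname{tr}\Theta=0$, Liouville's theorem gives $\det X=e^{q\varphi}/\det C_1$. The quotient of two solutions is therefore entire and tends to $I$. This proves uniqueness.

For existence we use the Deift–Zhou method. Let $t$ be large, and put
$$s=t^{3/2},\qquad\lambda=\sqrt{2s},\qquad\delta=e^{-4s/3},\qquad z=\sqrt t\,\zeta .$$
In §§3–5, $x$ and $y$ denote the local coordinates
$$x=\lambda(\zeta-1)\sqrt{(2+\zeta)/3},\qquad y=\lambda(\zeta+1)\sqrt{(2-\zeta)/3}$$
on the discs $D_+=\{|\zeta-1|\le\frac14\}$ and $D_-=\{|\zeta+1|\le\frac14\}$. On the respective discs,
$$\varphi=-\tfrac{2s}3+\tfrac{x^2}2,\qquad \varphi=\tfrac{2s}3-\tfrac{y^2}2,\qquad \tfrac{|x|^2}2,\ \tfrac{|y|^2}2<\tfrac s{10}.$$

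The set $\operatorname{Im}\varphi=0$ consists of $\mathbb R$ and two hyperbola branches $\Gamma_\pm$ through $\pm1$. It cuts the plane into regions $\Omega_1,\dots,\Omega_6$ asymptotic to the sectors in (2). Near each ray, (8) changes $Y_kY_\infty^{-1}$ only by a factor exponentially close to $I$ as $z\to\infty$. So we may impose (2) on $\Omega_k$ instead. Inside the discs, these regions are the quadrants of $x$ or $y$.

### Outer approximation

Let $\nu_n=n\kappa$ for $n<q$, and let $\nu_q=0$. Then $\nu_{n+1}-\nu_n=\theta_n$. With principal branches, put
$$\sigma_n=\alpha_n\Big(\frac{\zeta+1}{\zeta-1}\Big)^{\nu_n},\qquad\tau_n=\gamma_n\,e^{\varphi}(-1-\zeta)^{-\nu_n}(1-\zeta)^{\nu_{n+1}},\qquad 0\le n<q.$$
The weights are defined by $\alpha_0=1$ and
$$\gamma_n=\alpha_n\frac{\delta^{1/2}\,\Gamma(\nu_n+1)}{\sqrt{2\pi}\,(2\lambda^2)^{\nu_n}2^{\nu_{n+1}}},\qquad
\alpha_{n}=\gamma_{n-1}\frac{\delta^{1/2}\,\Gamma(\nu_{n})}{\sqrt{2\pi}\,(2\lambda^2)^{\nu_{n}}2^{\nu_{n-1}}}\quad(n\ge1).$$
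In particular,
$$\alpha_n=\delta^n(8s)^{-\kappa n^2}\prod_{j=1}^n\frac{\Gamma(j\kappa)\,\Gamma(1+(j-1)\kappa)}{2\pi}.\tag{9}$$

Let $\Phi=\operatorname{diag}(\sigma_0,\dots,\sigma_{q-1},\tau_0,\dots,\tau_{q-1})$. Then $\Phi=\Delta(I+O(1/\zeta))Y_\infty$, where $\Delta$ is diagonal with entries $\alpha_n$ followed by $\gamma_nt^{-\theta_n/2}$. In $\Omega_k$, outside the discs, we look for the solution in the form
$$\Delta Y_k=R\,\Phi,\qquad R(\infty)=I.\tag{10}$$

Outside the discs, up to factors bounded by powers of $s$ and $1+|\zeta|$,
$$|\tau_n/\sigma_n|\approx|e^{\varphi-2s/3}|,\qquad|\sigma_{n+1}/\tau_n|\approx|e^{-\varphi-2s/3}|.\tag{11}$$
We check that every jump of $R$ outside the discs is $I+O(e^{-cs(1+|\zeta|)})$.

- On $\Gamma_+$ we have $\varphi<-2s/3$. By (8a), the off-diagonal entries of the jump are multiples of $\tau_n/\sigma_n$ and $\tau_{n-1}/\sigma_n$.
- On $\Gamma_-$ we have $\varphi>2s/3$. By (8b), they are multiples of $\sigma_n/\tau_n$.
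- On $(-\infty,-1)$ we have $\varphi<2s/3$. By (8c), they are multiples of $\tau_n/\sigma_n$ and $\tau_{n+1}/\sigma_n$.
- On $(1,\infty)$ we have $\varphi>-2s/3$. The factor $a^{-2}$ in (8d) is the jump of $\tau_n$. The remaining entries are multiples of $\sigma_{n+1}/\tau_n$.
- On $(-1,1)$ we have $|\varphi|<2s/3$. Order the columns as $H_0,J_0,H_1,J_1,\dots$. The identity $a^{-n}J_n^+-a^nJ_n^-=-[n+1]G_{n+1}$ and (8b) give $H_n^+=a^{-2n}H_n^-$ and $J_n^+=a^{2n}J_n^-$ modulo later columns. The factors $a^{\mp2n}$ are the jumps of $\sigma_n$ and $\tau_n$. By (11), each term of $\sigma_0,\tau_0,\sigma_1,\tau_1,\dots$ is exponentially smaller than the one before.

In each case (11) gives the required bound.

### The discs

In $D_\pm$ we put $\Delta X=RX^\pm$, with the following holomorphic matrices $X^\pm$.

**The matrix $X^-$.** For $0\le n<q$ write $\nu=\nu_n$ and $k_n=\Gamma(\nu+1)/\sqrt{2\pi}$. The columns $(G_n,F_{n+1})$ of $X^-$ vanish outside the rows $(n,q+n)$. In those rows they equal
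$$k_ne^{-y^2/2}\begin{pmatrix}b_n&0\\0&\tilde b_n\end{pmatrix}\begin{pmatrix}w_{\nu+1}(-y)&w_{\nu+1}(y)\\w_\nu(-y)&-w_\nu(y)\end{pmatrix},$$
where
$$b_n=\sigma_n(-y)^{-\nu},\qquad\tilde b_n=\tau_n(-y)^\nu e^{y^2/2}/k_n .$$

**The matrix $X^+$.** For $1\le n<q$ and $\nu=\nu_n$, the columns $(F_n,G_n)$ vanish outside the rows $(n,q+n-1)$. In those rows they equal
$$\begin{pmatrix}d_n&0\\0&\tilde d_n\end{pmatrix}\begin{pmatrix}w_\nu(x)&w_\nu(-x)\\-\nu w_{\nu+1}(x)&\nu w_{\nu+1}(-x)\end{pmatrix},$$
where, for $\pm\operatorname{Im}\zeta>0$,
$$d_n=\sigma_nx^\nu,\qquad\tilde d_n=a^{\pm1}\tau_{n-1}x^{-\nu}e^{-x^2/2}\,\Gamma(\nu)/\sqrt{2\pi}.$$
The column $G_0$ is the zeroth unit vector. The column $F_q$ is $-\gamma_{q-1}e^\varphi(\zeta+1)^{-\nu_{q-1}}$ times the last unit vector.

The branch cuts cancel in $b_n,\tilde b_n,d_n,\tilde d_n$, so these functions are holomorphic and nonzero in their discs. By the choice of weights,
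$$b_n(-1)=\tilde b_n(-1)=\alpha_n(2\lambda)^{-\nu_n},\qquad d_n(1)=\tilde d_n(1)=\alpha_n(2\lambda)^{\nu_n}.$$
Thus $b_n/\tilde b_n$ and $d_n/\tilde d_n$ are independent of $t$ and equal $1$ at the centers.

Apart from these diagonal prefactors, each block is the Wronskian matrix of two solutions of a second order linear equation. Its determinant is nonzero at the center, because $w_\nu(0)>0$. Hence $X^\pm$ is invertible throughout $D_\pm$.

The jump of $R$ on $\partial D_\pm\cap\Omega_k$ is $X^\pm C_k\Phi^{-1}$. We now compute it.

On $\partial D_-$, the column $G_{n+1}$ of $X^-$ is $O(s^{c}\delta^{n+1}e^{s/10})$, while $|\sigma_n|,|\tau_n|\ge s^{-c}\delta^ne^{-s/10}$. So we may drop $G_{n+1}$ from (1) with exponentially small error. This leaves
$$H_n^\pm=a^{\mp n}(G_n+e^{\pm i\pi\nu}F_{n+1}),\qquad J_n^\pm=-a^{\pm n}F_{n+1}.$$
Apply (7) to $H_n^\pm$. Apply (6) to $G_n$ in $\Omega_3,\Omega_4$ and to $F_{n+1}$ in $\Omega_2,\Omega_5$. Use $(-y)^\nu=a^{\mp n}y^\nu$ for $\pm\operatorname{Im}y>0$. The jump is then a direct sum, over the index pairs $(n,q+n)$, of the blocks
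$$\begin{pmatrix}1&-(b_n/\tilde b_n)\,y^{-1}\\ \nu_n(\tilde b_n/b_n)\,y^{-1}&1\end{pmatrix}.\tag{12}$$

On $\partial D_+$, apply (7) to $J_{n-1}^\pm=a^{\mp1}(G_n-e^{\pm i\pi\nu}F_n)$. Apply (6) to $F_n$ in $\Omega_1,\Omega_6$ and to $G_n$ in $\Omega_2,\Omega_5$. In the latter regions we may replace $H_n^\pm$ by $a^{\mp n}G_n$, since $\tau_n/\sigma_n$ is exponentially small. The jump is the identity in the indices $0$ and $2q-1$. In the index pairs $(n,q+n-1)$ it has the blocks
$$\begin{pmatrix}1&(d_n/\tilde d_n)\,x^{-1}\\-\nu_n(\tilde d_n/d_n)\,x^{-1}&1\end{pmatrix}.\tag{13}$$

In (12) and (13) each entry is multiplied by a series $1+\cdots$ in $y^{-2}$ or $x^{-2}$, and exponentially small terms are omitted. So (B) applies, with $W_1$ block off-diagonal and $W_2$ diagonal. It follows that $R_2$ is block diagonal. Reading off the principal parts of $W_1$, we obtain the following.

**Lemma 4.** *For large $t$ the Riemann–Hilbert problem is solvable, and $R=I+O(\lambda^{-1})$ uniformly. Outside the discs,*
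$$R=\begin{pmatrix}I+O(\lambda^{-2})&\lambda^{-1}U+O(\lambda^{-3})\\O(\lambda^{-1})&I+O(\lambda^{-2})\end{pmatrix},\qquad U_{nn}=-\frac1{\zeta+1},\quad U_{n+1,n}=\frac1{\zeta-1},$$
*and all other entries of $U$ vanish. The same estimates hold for the coefficients and remainders of the series at $\zeta=\infty$.*

## 4. The Lax pair and the polynomial solutions

### Proof of Theorem 1(i)

Apply (C) to the function equal to $X$ in the unit disc and to $Y_kY_\infty^{-1}$ in the sectors outside it. By Lemma 4, $X$ is meromorphic in $t$. The matrices $Y_kY_\infty^{-1}$ have a common asymptotic series $\hat Y=I+m_1/z+\cdots$.

Let $D=\operatorname{diag}(0,I)$ and $S=\hat YD\hat Y^{-1}=D+\sum_{j\ge1}S_jz^{-j}$. By Liouville's theorem,
$$X_zX^{-1}=(z^2-t)D+zS_1+S_2,\qquad X_tX^{-1}=-zD-S_1=\begin{pmatrix}0&u\\v&-z\end{pmatrix}=:B .$$
The identities $S^2=S$ and $S_t=[B,S]$ give
$$S_2=\begin{pmatrix}uv&-u'\\v'&-vu\end{pmatrix},\qquad S_3^{11}=u'v-uv',\qquad S_3^{22}=v'u-vu'.$$
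Thus $X_z=AX$. The coefficient of $1/z$ in $X_zX^{-1}$ must vanish, so $S_3-tS_1+\operatorname{diag}(0,\Theta)=0$. Its diagonal blocks are the last two equations of (5). The first two are the off-diagonal blocks of $A_t-B_z=[B,A]$.

If $q=1$, then $\Theta=0$ and there are no jumps on $\mathbb R$. With $\Gamma_\pm$ oriented upward, the jumps of $Y_kY_\infty^{-1}$ are
$$\begin{pmatrix}1&0\\-e^\varphi&1\end{pmatrix}\text{ on }\Gamma_+,\qquad\begin{pmatrix}1&e^{-\varphi}\\0&1\end{pmatrix}\text{ on }\Gamma_- .$$
Both are $I+O(\delta^{1/2})$. The first term of the Neumann series is Airy's integral, and it gives $u\sim v\sim\operatorname{Ai}(t)$. By (5), $u/v$ is constant. So $u=v$ is the Hastings–McLeod function. ∎

### Polynomial solutions

Using the last two equations of (5), one computes
$$A^2+(t-z^2)A=\begin{pmatrix}-h&-u\Theta\\-\Theta v&z\Theta-\tilde h\end{pmatrix}.$$
Hence $C=\kappa B+A_z+A^2+(t-z^2)A$, which means that
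$$\mathcal P(rX)=(\mathcal Lr)X.\tag{14}$$
We also have
$$e^{-\varphi}\mathcal P(e^\varphi\psi)=\kappa\psi_t+\psi_{zz}+(z^2-t)\psi_z+(2-\kappa)z\psi.\tag{15}$$

Consider a formal series $\psi$ in descending powers of $z$, of degree $\gamma$. The operator $\mathcal P$ raises its degree by exactly one, unless $\gamma=0$, in which case the degree does not increase. The operator (15) behaves in the same way, with exceptional degree $\kappa-2$.

Call a polynomial row vector $r$ *admissible* if
$$(r\hat Y)_n=O(1),\qquad(r\hat Y)_{q+n}=O(z^{\kappa-2-\theta_n}),\qquad0\le n<q.$$
The exponent $\kappa-2-\theta_n$ is $-2$ for $n<q-1$, and $p-2$ for $n=q-1$. Apply the degree observation to the entries of $r\hat YY_\infty$. It shows that **$\mathcal L$ preserves admissibility, and every polynomial solution of (3) is admissible.**

Let $(\cdot)_+$ denote the polynomial part. The map $r\mapsto(r\hat Y)_+$ is a degree preserving bijection of polynomial vectors. So admissible vectors have degree at most $\max(p-2,0)$. They are described by $q+p-1$ parameters subject to $q-1$ linear constraints. The constraints say that the coefficient of $1/z$ vanishes in the entries $q,\dots,2q-2$ of $r\hat Y$.

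We make this explicit for large $t$. Put $\tilde r=r\Delta^{-1}$, viewed as a polynomial in $\zeta$. By (10), $rY_k=\tilde rR\Phi$, so admissibility imposes the same growth conditions on $\tilde rR$. Write
$$(\tilde rR)_+=(e_0,\dots,e_{q-1},0,\dots,0,\lambda^{-1}\varrho),\qquad\deg\varrho\le p-2,$$
with $\varrho=0$ if $p=1$. Set $\|r\|=|e|+|\varrho|$, using fixed norms on the coefficients.

Since $\tilde r=((\tilde rR)_+R^{-1})_+$, Lemma 4 gives, coefficientwise,
$$\tilde r=\Big(e+O(\lambda^{-2}\|r\|),\ \ \lambda^{-1}(0,\dots,0,\varrho)+O(\lambda^{-3}\|r\|)\Big).\tag{16}$$
Multiplying by $R$, we get
$$\lambda(\tilde rR)_{q+n}=\frac{e_{n+1}}{\zeta-1}-\frac{e_n}{\zeta+1}+O(\lambda^{-2}\|r\|),\qquad n<q-1,$$
$$\lambda(\tilde rR)_{2q-1}=\frac{\omega(\zeta)}{\zeta+1}+O(\lambda^{-2}\|r\|),\qquad\omega:=(\zeta+1)\varrho-e_{q-1}.\tag{17}$$
These estimates hold on compact sets outside the discs, and coefficientwise at infinity. The constraints therefore take the form
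$$e_{n+1}-e_n=O(\lambda^{-2}\|r\|),\qquad n<q-1.\tag{18}$$
For large $t$ they are linearly independent. So the admissible space has dimension $p$, and on it $|\omega|\asymp\|r\|$.

The constraints have meromorphic coefficients. Hence the admissible vectors also have dimension $p$ over the field of meromorphic germs at any $t_0\in\mathbb C$.

**Lemma 5.** *The polynomial solutions of (3) form a space of dimension $p$. For each of them, $rX$ is entire in $(t,z)$ and the $E_n$ are entire. The functions $\Psi_n=rF_n$, $0\le n<q$, satisfy*
$$\mathcal P\Psi_n=0,\qquad\Psi_n(t,+\infty)=E_n(t),\qquad\Psi_n(t,-\infty)=E_{n-1}(t),\tag{19}$$
*where $E_{-1}=0$. The limits are locally uniform in $t$.*

*Proof.* Fix $t_0\in\mathbb C$, possibly a pole of $X$. Let $\mathcal O$ be the ring of holomorphic germs at $t_0$. Let $\mathcal M$ be the $\mathcal O$-module of admissible meromorphic germs $r$ such that $rX$ has no pole at $t_0$.

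Multiplication by a power of $t-t_0$ moves any admissible germ into $\mathcal M$. On the other hand, $r=(rX)X^{-1}$ shows that the elements of $\mathcal M$ have poles of bounded order. Since $\mathcal O$ is a principal ideal domain, $\mathcal M$ is free of rank $p$.

By (14), $\mathcal L\mathcal M\subset\mathcal M$. Also $\mathcal L(cr)=\kappa c'r+c\mathcal Lr$ for scalar $c(t)$. In a basis of $\mathcal M$, equation (3) is thus a linear system of rank $p$ with holomorphic coefficients. It has $p$ independent solutions near $t_0$, all lying in $\mathcal M$. As $\mathbb C$ is simply connected, these continue to global solutions, and $rX$ is entire.

Put $M=\hat Y^{21}(\hat Y^{11})^{-1}$. The equation $X_t=BX$ gives $M_t=v-zM-MuM$, so $M=\sum M_kz^{-k}$ with $M_k$ as in (4). The first $q$ entries of $r\hat Y$ are $(f+gM)\hat Y^{11}$. They are bounded, so they tend to $(E_0,\dots,E_{q-1})$.

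Away from the poles, (2) now gives $rF_n\to E_n$ as $z\to+\infty$. It also gives $rH_n^+\to E_n$ and $rG_n\to0$ as $z\to-\infty$. By (1),
$$F_0=G_0,\qquad F_{n+1}=H_n^+-a^{-n}G_n+a^{-n-1}G_{n+1}.\tag{20}$$
This proves the limits in (19) away from the poles. By the maximum principle in $t$, the convergence is locally uniform on all of $\mathbb C$. In particular the $E_n$ are entire. ∎

For large $t$, comparison with (10) gives
$$E_n=\alpha_ne_n.\tag{21}$$

## 5. The recessive solution

### Proof of Theorem 1(ii)

It remains to establish the growth rates. Let $r$ solve (3). Consider $\psi=e^{-\varphi}rJ_{q-1}^+$ as a function of $(t,\zeta)$, with $\zeta$ in the disc $K=\{|\zeta-i|\le\frac14\}\subset\Omega_2$. By (17),
$$\psi=\gamma_{q-1}\lambda^{-1}(-1-\zeta)^{\kappa-p}\Big(\frac{\omega(\zeta)}{\zeta+1}+O(\lambda^{-2}|\omega|)\Big).$$
Since $\deg\omega\le p-1$, the main term lies in the span of the functions
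$$\psi_m=(-1-\zeta)^{\kappa-p-1+m}(1-\zeta)^{p-1-m},\qquad0\le m<p.$$

Choose linear functionals $\ell_m$ dual to the $\psi_m$, each a fixed combination of evaluations at interior points of $K$. Put $c_m(t)=\ell_m(\psi)$. Then
$$\psi=\sum_mc_m\psi_m+O(\lambda^{-2}|c|)\ \text{ on }K,\qquad|c|\asymp\gamma_{q-1}\lambda^{-1}\|r\|.\tag{22}$$
In the variables $(t,\zeta)$, equation (15) gives
$$\kappa\psi_t=-\sqrt t\,\big[(\zeta^2-1)\psi_\zeta+(2-\kappa)\zeta\psi\big]+t^{-1}\big[\tfrac\kappa2\zeta\psi_\zeta-\psi_{\zeta\zeta}\big].$$
The operator in the first bracket multiplies $\psi_m$ by $2p-2m-\kappa$. Apply $\ell_m$ and use Cauchy's estimates on the error in (22). The result is
$$\frac{dc_m}{ds}=-\frac23\Big(2q-1-\frac{2m}\kappa\Big)c_m+O(s^{-1}|c|).\tag{23}$$

In particular, $c(t)$ never vanishes at large $t$ unless $r=0$. So $r\mapsto c(t)$ is an isomorphism from the solution space onto $\mathbb C^p$, and (23) is a linear system to which (D) applies.

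For a solution of index $m$, the polynomial $\omega$ is asymptotically proportional to $(\zeta+1)^m(\zeta-1)^{p-1-m}$. If $p\ge2$ this is not constant, so $|\varrho|\asymp\|r\|$. By (16) and (22), the largest coefficient of the last entry of $r$ then has modulus $|c|$, up to powers of $t$. This proves (ii). ∎

**Lemma 6.** *Let $r$ be recessive. For large $t$ we have $E_0(t)\neq0$, and as $t\to\infty$,*
$$E_n=\alpha_nE_0\,(1+O(s^{-1})),\tag{24}$$
$$\sup_{z\in\mathbb R}\Big|\frac{\Psi_n(t,z)}{E_0(t)}\Big|=O(1),\qquad\sup_{z\ge0}\Big|\frac{\Psi_n(t,z)}{E_0(t)}-\mathbf 1_{n=0}\Big|\to0.\tag{25}$$

*Proof.* Here $\omega$ is asymptotically proportional to $(\zeta-1)^{p-1}$, which does not vanish at $-1$. Hence $|e_{q-1}|=|\omega(-1)|\asymp\|r\|$. Together with (18) and (21), this gives $|E_0|\asymp\|r\|$ and (24).

Fix $t$ and divide $r$ by the number $E_0(t)$. By Lemma 4 and (16), the first $q$ entries of $\tilde rR$ are now $1+O(\lambda^{-1})$, uniformly in $\zeta$. The other entries are $O((1+|\zeta|)^p)$. We examine five intervals.

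- For $\zeta\ge\frac54$, we have $\Psi_n=(\tilde rR)_n\sigma_n$. Here $\sigma_0=1$, and $\sigma_n$ is exponentially small for $n\ge1$.
- In $D_+$, we have $rX=\tilde rRX^+$. The column $F_0$ of $X^+$ is the zeroth unit vector. For $1\le n<q$, the column $F_n$ is $O(s^c\delta e^{s/10})$.
- For $|\zeta|\le\frac34$, use (8a). All entries of $\Phi$ except $\sigma_0$ are exponentially small, so again $\Psi_n=\mathbf 1_{n=0}+o(1)$.
- In $D_-$, the blocks of $X^-$ with $n\ge1$ are exponentially small. The block $n=0$ is bounded for real $y$, because $b_0,\tilde b_0$ are independent of $t$ and $e^{-y^2/2}w_1(y)=\int_y^\infty e^{-\xi^2/2}d\xi$.
- For $\zeta\le-\frac54$, use (20), together with $|\sigma_n|\le\alpha_n$ and $\tau_n=O(e^{-cs|\zeta|^3})$.

These bounds give (25). ∎

## 6. Identification with the eigenvalue laws

### Proof of Theorem 1(iii)

Let $r$ be recessive, and put $\Psi_n=0$ for $n<0$. By Lemma 5, each $\Psi_n$ is continuous and bounded on $[t,T]\times[-\infty,\infty]$ for any real $t<T$.

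Start the diffusion (A) at $(t,z)$ with $z\in(-\infty,\infty]$. Since $\mathcal P\Psi_n=0$, Itô's formula shows that $\Psi_n$, evaluated along the path and stopped at the first explosion, is a bounded martingale. If $z=+\infty$, apply this from time $t+\varepsilon$ and let $\varepsilon\to0$.

At an explosion, (19) gives $\Psi_n(\cdot,-\infty)=\Psi_{n-1}(\cdot,+\infty)$. Let $N_T$ be the number of explosions up to time $T$. Applying the strong Markov property at most $n+1$ times, we get
$$\Psi_n(t,z)=\mathbb E_{t,z}\big[\Psi_{n-N_T}(T,Z_T)\big].$$

Almost surely, $N_T=N_\infty$ and $Z_T\ge0$ for all large $T$. By (25) and bounded convergence,
$$\lim_{T\to\infty}\frac{\Psi_n(t,z)}{E_0(T)}=\mathbb P_{t,z}(N_\infty=n).$$
Take $n=0$, $z=+\infty$ and $t$ large. Then both the numerator and the probability are nonzero, so $E_0(T)$ has a finite nonzero limit. Normalize this limit to be $1$. Then
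$$\Psi_n(t,z)=\mathbb P_{t,z}(N_\infty=n)$$
for all real $t$ and all $z\in(-\infty,\infty]$. By (A) and Lemma 5, this is (iii). ∎

### Proof of Corollary 2

Write $\kappa=p/q$ with $q>n$. Then $\mathbb P(\xi_n\le x)=E_0+\dots+E_{n-1}$, which is entire.

This function lies in the field generated over $\mathbb C(t)$ by the entries of $u,u',v,v'$ and the coefficients of $r$. That field is finitely generated, and by (3) and (5) it is closed under differentiation. So the function and its derivatives are algebraically dependent.

For the tail, apply the strong Markov property at the $n$th explosion. Since $\mathbb P(N(x)\ge1)$ decreases in $x$,
$$\mathbb P(N(x)\ge n+1)\le\mathbb P(N(x)\ge n)\,(1-E_0).$$
Hence $\mathbb P(\xi_n>x)=E_n\,(1+O(1-E_0))$. For $n=1$, this and (24) show that $1-E_0$ is exponentially small. Then (24) gives $\mathbb P(\xi_n>x)=\alpha_n(1+O(s^{-1}))$ for each $n$. Substitute $s=\kappa x^{3/2}$ in (9). ∎

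## 7. Proof of Theorem 3

Let $\Psi(t,z)=\mathrm{TW}_{\beta,w}(x)$.

Suppose $\beta$ is rational. Then $\partial_z^k\Psi=r_kF_0$, where $r_0=r$ and $r_{k+1}=\partial_zr_k+r_kA$. The $2q+1$ vectors $r_0,\dots,r_{2q}$ are linearly dependent over the rational functions of $z$ with meromorphic coefficients. Clearing denominators gives the required equation.

Conversely, let $\kappa$ be irrational and suppose such an equation holds on a rectangle. We first note that $\Psi_z>0$ everywhere. Indeed, $\Psi_z\ge0$ by monotonicity of the diffusion in its starting point, and $\Psi_z$ solves a linear parabolic equation. If it vanished at a point, the strong maximum principle would make $\Psi(t,\cdot)$ constant for that $t$. But its limits at $\mp\infty$ are $0$ and $\mathrm{TW}_\beta(x)>0$.

**Step 1: $\mathcal P$ preserves formal solutions.** Let $\mathbb K$ be the field of fractions of the analytic functions on the $t$-interval. The operators in $\mathbb K(z)[\partial_z]$ that annihilate $\Psi$ form a nonzero left ideal. Let
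$$L=\partial_z^d+\ell\,\partial_z^{d-1}+\cdots,\qquad d\ge1,$$
be its monic generator. Write $\mathcal P=\kappa\partial_t+\mathcal D$.

Differentiating $L\Psi=0$ in $t$ shows that $\kappa L_t-L\mathcal D$ annihilates $\Psi$. It is therefore a left multiple of $L$. Consequently $Ly=0$ implies $L\mathcal Py=0$, in any extension in which $\partial_t$ and $\partial_z$ commute.

Let $b\in\overline{\mathbb K}\cup\{\infty\}$, with local coordinate $\xi=z-b$ or $\xi=1/z$. By the Hukuhara–Turrittin theorem [PS, Ch. 3], $L$ has a basis of $d$ formal solutions of the form
$$e^{\chi}\,\xi^{\alpha}\sum_{j\ge0}\xi^{j/N}\pi_j(\log\xi).$$
Here $\alpha\in\overline{\mathbb K}$, the $\pi_j$ are polynomials, and $\chi$ is a polynomial in $\xi^{-1/N}$ without constant term. The derivation $\partial_t$ extends to $\overline{\mathbb K}$ and acts on these expressions by the chain rule.

Fix $\chi$ and the class of $\alpha$ modulo $\mathbb Q$. The corresponding solutions form a finite-dimensional space that is preserved by $\mathcal P$. Only finitely many leading exponents occur in this space, since solutions with distinct leading exponents are independent.

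**Step 2: finite points.** Suppose $\chi\neq0$ has a pole of order $k$. Then the term $\chi_z^2$ makes $\mathcal P$ lower every leading exponent by exactly $2k+2$. This is impossible by Step 1, so $\chi=0$.

Suppose a solution is not a power series in $\xi$. Consider its lowest term that is not a constant multiple of a nonnegative integer power of $\xi$. The operator $\partial_z^2$ turns it into another nonzero term of this kind, with exponent smaller by $2$. The other parts of $\mathcal P$ preserve power series and lower exponents by at most $1$. Iterating $\mathcal P$ produces infinitely many leading exponents, which is again impossible.

So all formal solutions at $b$ are power series. Their Wronskian satisfies $W_z=-\ell W$. Hence $-\ell$ has at most a simple pole at $b$, with residue a nonnegative integer.

**Step 3: infinity.** We have
$$e^{-\chi}\mathcal P(e^\chi\psi)=\big[\chi_z(\chi-\varphi)_z+\kappa\chi_t+\chi_{zz}\big]\psi+(2\chi-\varphi)_z\psi_z+\psi_{zz}+\kappa\psi_t .$$
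In a given space from Step 1, choose a solution $e^\chi\psi$ for which $\psi=z^\gamma\pi(\log z)+\cdots$ has maximal degree $\gamma$. The operator above cannot raise this degree.

Suppose $\chi\notin\{0,\varphi\}$. Let $k,k'>0$ be the degrees of $\chi$ and $\chi-\varphi$, so that $\max(k,k')\ge3$. The product $\chi_z(\chi-\varphi)_z$ raises the degree by $k+k'-2>0$. The term $\chi_t$ raises it by at most $\min(k,\max(1,k'))$, and the remaining terms by at most $\max(k,k')-2$. Both bounds are smaller than $k+k'-2$, so the degree does increase. Hence $\chi\in\{0,\varphi\}$.

The coefficient of $z^{\gamma+1}$ must vanish. For $\chi=0$ this says $\gamma\pi+\pi'=0$, which forces $\gamma=0$. For $\chi=\varphi$ it says $(\gamma+2-\kappa)\pi+\pi'=0$, which forces $\gamma=\kappa-2$. Here $\pi'$ is the derivative of the polynomial $\pi$.

**Step 4: residues.** Let $d_1$ be the number of basis solutions at infinity with $\chi=\varphi$. The Wronskian of the basis is $e^{d_1\varphi}$ times a series of some degree $\rho\in d_1\kappa+\mathbb Q$. Thus
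$$-\ell=d_1\varphi_z+\rho/z+O(z^{-2}).$$
So $\rho$ is the sum of the finite residues of $-\ell$. By Step 2 it is a nonnegative integer. Since $\kappa$ is irrational, $d_1=0$.

By Step 3, all solutions at infinity now have degree at most $0$. Therefore $\rho\le-d(d-1)/2$, which forces $d=1$ and $\rho=0$. Then $\ell$ has no poles and vanishes at infinity, so $L=\partial_z$. This contradicts $\Psi_z>0$. ∎

## References

[BCR] M. Bertola, M. Cafasso, V. Rubtsov, *Noncommutative Painlevé equations and systems of Calogero type*, Comm. Math. Phys. 363 (2018).

[BGS] M. Bershtein, A. Grigorev, A. Shchechkin, *(1,k) CFT and RH problem with the c=−2 case*, arXiv:2607.18120.

[BIK] A. Bolibruch, A. Its, A. Kapaev, *On the Riemann–Hilbert–Birkhoff inverse monodromy problem and the Painlevé equations*, St. Petersburg Math. J. 16 (2005).

[BN] G. Borot, C. Nadal, *Right tail asymptotic expansion of Tracy–Widom beta laws*, Random Matrices Theory Appl. 1 (2012).

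[BV] A. Bloemendal, B. Virág, *Limits of spiked random matrices I*, Probab. Theory Related Fields 156 (2013).

[D] P. Deift, *Some open problems in random matrix theory and the theory of integrable systems. II*, SIGMA 13 (2017).

[DKMVZ] P. Deift, T. Kriecherbauer, K. McLaughlin, S. Venakides, X. Zhou, *Strong asymptotics of orthogonal polynomials with respect to exponential weights*, Comm. Pure Appl. Math. 52 (1999).

[DLMF] *NIST Digital Library of Mathematical Functions*, Chapter 12.

[DV] L. Dumaz, B. Virág, *The right tail exponent of the Tracy–Widom β distribution*, Ann. Inst. H. Poincaré Probab. Statist. 49 (2013).

[DZ] P. Deift, X. Zhou, *A steepest descent method for oscillatory Riemann–Hilbert problems*, Ann. of Math. 137 (1993).

[GIKM] T. Grava, A. Its, A. Kapaev, F. Mezzadri, *On the Tracy–Widom$_\beta$ distribution for β=6*, SIGMA 12 (2016), 105.

[H] P. Hartman, *Ordinary Differential Equations*, Wiley, 1964.

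[ILT] N. Iorgov, O. Lisovyy, J. Teschner, *Isomonodromic tau-functions from Liouville conformal blocks*, Comm. Math. Phys. 336 (2015).

[IP] A. Its, A. Prokhorov, *On β=6 Tracy–Widom distribution and the second Calogero–Painlevé system*, arXiv:2010.06733.

[L] Y. Li, *On the open question of the Tracy–Widom distribution of β-ensemble with β=6*, arXiv:1812.00522.

[PS] M. van der Put, M. Singer, *Galois Theory of Linear Differential Equations*, Springer, 2003.

[R1] I. Rumanov, *Classical integrability for beta-ensembles and general Fokker–Planck equations*, J. Math. Phys. 56 (2015).

[R2] I. Rumanov, *Painlevé representation of Tracy–Widom$_\beta$ distribution for β=6*, Comm. Math. Phys. 342 (2016).

[RRV] J. Ramírez, B. Rider, B. Virág, *Beta ensembles, stochastic Airy spectrum, and a diffusion*, J. Amer. Math. Soc. 24 (2011).

[TW] C. Tracy, H. Widom, *Level-spacing distributions and the Airy kernel*, Comm. Math. Phys. 159 (1994); *On orthogonal and symplectic matrix ensembles*, ibid. 177 (1996).

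[Z] X. Zhou, *The Riemann–Hilbert problem and inverse scattering*, SIAM J. Math. Anal. 20 (1989).
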